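\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[paper=a4paper]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Per}{Per}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Multiplier rigidity for entire functions of bounded type}
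\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of McMullen's rigidity theorem for transcendental entire
functions with a bounded set of singular values. A holomorphic family of such
functions along which the multipliers of period at most three do not change
lies in a single affine conjugacy class. The bound on the period is universal,
and there are no exceptions of Latt\`es type. It follows that every non-trivial
family over a quasi-projective variety has bifurcations of period at most three,
and that this class contains no generally convergent root-finding algorithm in
degree three or more. The proof extracts a cohomological equation from the short
cycles that accumulate at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}
Can a holomorphic map be deformed without changing the multipliers of its
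periodic orbits? For rational maps of the sphere, McMullen~\cite{mcm} showed that
the flexible Latt\`es maps give the only such deformations. He deduced this from
a theorem about bifurcations: apart from the same exceptions, a stable algebraic
family of rational maps is trivial. His motivation was a question of
Smale~\cite{smale} on root-finding algorithms. Ji and Xie~\cite{ji-xie} later
gave another proof, based on homoclinic orbits, and Huguin~\cite{huguin} showed
that for polynomials the periods $1$ and $2$ already suffice.

This paper treats these questions for transcendental entire functions. The
bifurcation theory of such functions goes back to Eremenko and
Lyubich~\cite{EL}; see~\cite{ABF} for meromorphic functions and~\cite{BGHR} for
an arithmetic rigidity theorem about multipliers. Two difficulties are absent
from the rational case. There are infinitely many cycles of a given period, so
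multipliers are not algebraic functions of the parameter. In addition, parameter
spaces may have infinite dimension, so no Noetherian argument bounds the periods
that have to be considered. Sullivan's rigidity theorem for conformal repellers
\cite{sullivan}, \cite{PU} is available in this setting, but it uses orbits of
all periods. To our knowledge, no transcendental version of the theorems of
McMullen and Huguin has appeared for a class of this generality.

\subsection{Bounded type and holomorphic families}\label{subs:families}
Let $f$ be a transcendental entire function. Its \emph{singular set} $S(f)$ is
the closure of the set of its critical values and finite asymptotic values. The
function has \emph{bounded type} if $S(f)$ is bounded, and \emph{finite type} if
$S(f)$ is finite. Functions of bounded type form the Eremenko--Lyubich class $\B$.

A \emph{family in $\B$} is a holomorphic map $(t,z)\mapsto f_t(z)$ from
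$\Lambda\times\C$ to $\C$, where $\Lambda$ is a connected complex manifold, such
that each $f_t$ is transcendental and the sets $S(f_t)$ are bounded locally
uniformly in $t$. For instance, fix $f\in\B$ and consider the maps $P\circ f\circ Q$, where
$P$ and $Q$ range over the polynomials of two given positive degrees. A family is
\emph{trivial} if all its members are conjugate by affine maps.

A family in $\B$ is \emph{natural} if, near every $t_0\in\Lambda$, one has
\begin{equation}\label{eq:natural}
f_t\circ\sigma_t=\tau_t\circ f_{t_0}
\end{equation}
for two holomorphic motions $\sigma_t$, $\tau_t$ of $\C$ based at $t_0$. The main
example comes from~\cite[\S 3]{EL}. When $f$ has finite type, the entire
functions obtained from $f$ by composition on both sides with homeomorphisms form
a complex manifold $M_f$ of dimension $\#S(f)+2$, and this is a natural family.

\subsection{Rigidity of the short spectrum}
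Call a cycle \emph{short} if its period is $1$, $2$ or $3$. We write
$\Mult_{\leq 3}(f)\subset\C$ for the set of multipliers of the short cycles of
$f$. This is just a set: we record neither the periods, nor the multiplicities,
nor which cycle has which multiplier.

\begin{mthm}\label{mthm:isospectral}
A family in $\B$ on which $\Mult_{\leq 3}$ is constant is trivial. More
generally, a family in $\B$ is trivial as soon as there is a countable set
containing the modulus of every element of $\Mult_{\leq3}(f_t)$, for every $t$.
\end{mthm}

Nothing is assumed about the order of growth, the number of singular values or
their orbits. In natural families, the spectrum separates a given function from
all its neighbours.

\begin{mthm}\label{mthm:local}
Let $(f_t)_{t\in\Lambda}$ be a natural family in $\B$. Every $t_0\in\Lambda$ has
a neighbourhood in which the inclusion
$\Mult_{\leq3}(f_t)\subset\Mult_{\leq3}(f_{t_0})$ implies that $f_t$ is affinely
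conjugate to $f_{t_0}$. In particular, a transcendental entire function $f$ of
finite type is locally determined in $M_f$, up to conjugacy, by
$\Mult_{\leq3}(f)$.
\end{mthm}

For rational maps, algebraicity turns such a local statement into the finiteness
of isospectral classes. We do not obtain finiteness here. It is false among all
functions of finite type (Example~\ref{eg:infinite}), and we leave it open inside
a single $M_f$.

\subsection{Families over algebraic varieties}
A family is \emph{stable} if every repelling cycle can be continued along every
path in $\Lambda$ and stays repelling. This holds when the Julia sets move
holomorphically near each parameter.

\begin{mthm}\label{mthm:stable}
Let $(f_t)_{t\in\Lambda}$ be a non-trivial family in $\B$, where $\Lambda$ is a
smooth connected quasi-projective variety. Then
$\bigcup_{t\in\Lambda}\Mult_{\leq3}(f_t)$ is dense in $\C$, and the family is not
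stable.
\end{mthm}

The dependence on $t$ only needs to be holomorphic. Here is the consequence for
Smale's question. Let $\Lambda$ be a non-empty Zariski open subset of the space
of monic polynomials of degree $d$. A family $(T_p)_{p\in\Lambda}$ is a
\emph{generally convergent algorithm} if $T_p^n(z)$ converges to a root of $p$
for all $(p,z)$ in a dense open subset of $\Lambda\times\C$. By~\cite{mcm}, there
is none made of rational maps when $d\geq4$. Transcendental functions of bounded
type do not help.

\begin{mcor}\label{mcor:algorithm}
For $d\geq3$, no family in $\B$ is a generally convergent algorithm.
\end{mcor}

For $d=2$ such an algorithm exists (Example~\ref{eg:sine}).

\subsection{Cycles near infinity}
A repelling cycle of $f_{t_0}$ persists for nearby parameters. We call it
\emph{stationary} if the differential of its multiplier vanishes at $t_0$. The
results above rest on a first order analysis, which only involves the short
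cycles lying outside a large disk. When the parameter is a complex number, a dot
denotes the derivative with respect to it.

\begin{mthm}\label{mthm:infinitesimal}
Let $(f_t)$ be a natural family in $\B$ parameterized by a disk centred at $0$,
and put $f=f_0$. Suppose that, for some $M$, every short cycle of $f$ contained
in $\set{\abs z>M}$ is stationary. Then there is an affine function $X$ such
that, at $t=0$,
\begin{equation}\label{eq:cohom}
\dot f=X\circ f-f'X .
\end{equation}
\end{mthm}

Equation~\eqref{eq:cohom} says that the family is tangent to the conjugacy class
of $f$. So if a natural family is not tangent to this class in any direction at
$t_0$, one can find local coordinates at $t_0$ among the multipliers of short
cycles.

Let us describe the argument. In logarithmic coordinates, we fix a composition of
one or two inverse branches of $f$. We close it up with a further branch that
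depends on two integers $k$ and $m$. This produces a double sequence of short
cycles. For fixed $k$, their stationarity gives a nearly vertical row of zeros of
a holomorphic function of polynomial growth in a half-plane. The row moves off to
the right as $k\to\infty$, and the limit function has to decay exponentially.
Comparing compositions of length one and two turns this decay into an exact
identity, namely~\eqref{eq:cohom} for a function $X$ defined near infinity.
Growth estimates then show that $X$ is affine.

Reading the nonlinearity of a branch on a sequence of cycles is also the
principle of the adjoint sequences of~\cite{ji-xie}. There the periods tend to
infinity, whereas ours stay bounded. Passing from isospectral to stable families
by a Liouville theorem follows McMullen's point of view, with the implication
reversed.

\subsection{Organization of the proofs}
Section~\ref{sec:log} sets up the logarithmic coordinates.
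Section~\ref{sec:cohom} contains the main step, Proposition~\ref{pro:cohom}.
Section~\ref{sec:affine} derives from it Theorem~\ref{mthm:infinitesimal} and a
variant for families that need not be natural, Theorem~\ref{thm:stationary}.
Theorems~\ref{mthm:isospectral}, \ref{mthm:local}, \ref{mthm:stable} and
Corollary~\ref{mcor:algorithm} are deduced from the latter in
Section~\ref{sec:consequences}.

\section{Logarithmic coordinates}\label{sec:log}

We write $\disk$ for the unit disk, $H=\set{\re\zeta>0}$ for the right
half-plane, and $H_r=\set{\re\zeta\geq r}$ for $r\geq1$. The letters $C$ and $c$
denote positive constants that may change from line to line.

\subsection{Branches}\label{subs:branches}
Let $(f_t)$ be a family in $\B$ and let $U\Subset\Lambda$ be a coordinate ball.
After conjugating all members by one dilation, we may assume that
\[
S(f_t)\cup\set{f_t(0)}\subset\disk\quad\text{for all }t\in U.
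\]
We then say that the family is \emph{normalized over $U$}. For $t\in U$, a
\emph{branch} of $f_t$ is a holomorphic map $\vp\colon H\to\C$ such that
\begin{equation}\label{eq:branch}
f_t\big(e^{\vp(\zeta)}\big)=e^{\zeta}.
\end{equation}
If $\vp$ is a branch, so is $\vp+2\pi i$. The following facts are essentially
those of~\cite[\S 2]{EL}.

\begin{lem}\label{lem:branches}
Let $t_1\in U$ and $f=f_{t_1}$.
\begin{enumerate}[\rm(1)]
\item If $\zeta\in H$ and $f(e^w)=e^\zeta$, exactly one branch $\vp$ satisfies
$\vp(\zeta)=w$. The map $e^{\vp}$ is a conformal isomorphism from $H$ onto a
component of $\set{\abs f>1}$.
\item Every branch satisfies $\abs{\vp'(\zeta)}\leq4\pi/\re\zeta$ on $H$, and
$\abs{\vp(\zeta)-\vp(1)}\leq C\log(2+\abs\zeta)$ on $H_1$, with $C$ absolute.
\item We have $\re\vp(\zeta)\to+\infty$ as $\zeta\to\infty$ in $H_1$. Moreover,
for each $s$ there is an $r$, independent of $t_1$ and $\vp$, such that
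$\vp(H_r)\subset H_s$.
\item Every branch $\vp$ of $f$ continues to branches $\vp_t$ of $f_t$, for $t$
near $t_1$, that are holomorphic in $(t,\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each component of $\set{\abs f>1}$ is an unramified covering of
$\C\setminus\overline\disk$. This covering is universal because $f$ is
transcendental, and the component does not contain $0$. This gives (1).

Since $e^\vp$ is injective, $\vp(H)$ contains no disk of radius larger than
$\pi$. The Koebe one-quarter theorem then gives the first bound in (2). The
second follows by integration along the broken line through $1$, $2\abs\zeta$,
$2\abs\zeta+i\im\zeta$ and $\zeta$.

The map $e^\vp$ sends $H_1$ homeomorphically onto a closed subset of $\C$, and
the $f_t$, $t\in U$, are uniformly bounded on $\set{\abs z\leq e^s}$. These two
remarks prove (3).

For (4), continue the solution $w=\vp(1)$ of $f_t(e^w)=e$ by the implicit
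function theorem, and let $\vp_t$ be the branch with this value at $1$. By (2),
Montel's theorem and uniqueness, $\vp_t$ is continuous in $t$. It is then
holomorphic in $(t,\zeta)$, by the implicit function theorem again.
\end{proof}

Using (3), we fix $r_2\geq r_1\geq64\pi^2$ such that all branches of all $f_t$,
$t\in U$, satisfy
\begin{equation}\label{eq:r1r2}
\vp(H_{r_1})\subset H_1\quad\text{and}\quad\vp(H_{r_2})\subset H_{r_1}.
\end{equation}
We put $R=e^{r_1}$. Thus $\abs{f_t(z)}>R$ implies $\abs z\geq e$.

\subsection{Cycles far from the origin}
The next lemma replaces the finiteness of the set of points of given period. It
says that a cycle can only escape to infinity if its multiplier does.

\begin{lem}\label{lem:proper}
For all $n\geq1$ and $L>0$ there is a $\rho$ with the following property. If
$t\in U$, $f_t^n(z)=z$ and $\abs{(f_t^n)'(z)}\leq L$, then $\abs z\leq\rho$. In
particular, $\Mult_{\leq3}(f_t)$ is a closed and discrete subset of $\C$.
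\end{lem}

\begin{proof}
Fix $M>1$. The first $n$ iterates of the $f_t$ are uniformly bounded on
$\set{\abs z\leq M}$. So if $\abs z$ is large enough, all the points
$z_j=f_t^j(z)$ of the cycle have modulus greater than $M$. Now
\[
(f_t^n)'(z)=\prod_{j=0}^{n-1}\frac{z_jf_t'(z_j)}{f_t(z_j)} .
\]
Each factor has the form $1/\vp'(\zeta)$ with $\re\zeta>\log M$. The product thus
has modulus at least $(\log M/4\pi)^n$, which exceeds $L$ for large $M$. The last
assertion follows because $f_t^n(z)-z$ has finitely many zeros in any disk.
\end{proof}

Cycles do sometimes escape: this happens for $e^z+te^{-z}$ as $t\to0$. In a
natural family they cannot. This is a very special case of Rempe's results on the
dynamics near infinity~\cite{rempe}, and we include a proof.

\begin{lem}\label{lem:persist}
Let $(f_t)$ be a natural family in $\B$ and let $t_0\in\Lambda$. There are a ball
$U'$ around $t_0$ and a number $M$ with the following property. For every
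$t_1\in U'$, every cycle of $f_{t_1}$ contained in $\set{\abs z>M}$ continues
holomorphically over the whole of $U'$ as a repelling cycle.
\end{lem}

\begin{proof}
Normalize the family over a ball $U$ centred at $t_0$ on which~\eqref{eq:natural}
holds. Along a path in $U$, the point $\tau_t^{-1}(e)$ avoids $S(f_{t_0})$. We
lift its trajectory by $f_{t_0}$ and apply $\sigma_t$. This shows that every
solution of $f_t(z)=e$ continues along every path. Hence every branch of every
$f_{t_1}$ continues over all of $U$.

For $\zeta\in H_{r_1}$, the function $t\mapsto\vp_t(\zeta)$ maps $U$ into $H$. By
the Schwarz lemma there is a smaller ball $U'$, independent of $\vp$ and $\zeta$,
such that
\[
\abs{\vp_t(\zeta)-\vp_{t_1}(\zeta)}\leq\tfrac18\re\vp_{t_1}(\zeta)
\qquad(t,t_1\in U').
\]
Take $\log M\geq r_1$. Write the points of the cycle as $e^{x_j}$, $j\in\Z/n\Z$,
where $x_j=\vp^j_{t_1}(x_{j+1})$ for suitable branches $\vp^j$. Let $\Delta$ be
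the closed polydisk with centre $(x_j)$ and radii $\frac12\re x_j$. For
$y\in\Delta$ and $t\in U'$, Lemma~\ref{lem:branches}(2) gives
\[
\big\vert\vp^j_t(y_{j+1})-x_j\big\vert\leq4\pi+\tfrac18\re x_j<\tfrac12\re x_j .
\]
So $y\mapsto(\vp^j_t(y_{j+1}))_j$ maps $\Delta$ into itself. It is a contraction
of ratio at most $8\pi/\log M<1$, and its fixed point gives the continuation.
\end{proof}

\subsection{Tempered and negligible functions}
Let $u$ be holomorphic near some half-plane $H_r$. We call $u$ \emph{tempered} if
$\abs{u(x)}\leq C\abs x^C$ on such a half-plane, and \emph{negligible} if
$\abs{u(x)}\leq C\abs x^Ce^{-c\re x}$. We write $u\approx v$ when $u-v$ is
negligible.

The product of a negligible function and a tempered function is negligible. A
negligible function $u$ has the negligible primitive $-\int_0^\infty u(x+s)\,ds$.
If $\Phi$ is univalent on $H$, with $\Phi(1)=0$ and $\Phi'(1)=1$, the Koebe
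distortion theorem gives
\begin{equation}\label{eq:koebe}
\abs{\Phi(w)}+\abs{\Phi'(w)}+\frac1{\abs{\Phi'(w)}}\leq C\abs w^C
\quad\text{and}\quad
\abs{\frac{\Phi''(w)}{\Phi'(w)}}\leq\frac4{\re w}
\end{equation}
on $H_1$, with $C$ absolute. In particular $1/\vp'$ is tempered for every branch
$\vp$, so \emph{$\vp'$ is never negligible}.

Since branches grow only logarithmically, approximate identities can be made
exact.

\begin{lem}\label{lem:exact}
Let $u$ be tempered and let $\vp$ be a branch. If $u\circ\vp\approx0$, then $u=0$.
\end{lem}

\begin{proof}
Suppose that $u\neq0$ and that $\abs{u(w)}\leq C_0\abs w^{C_0}$ on $H_r$, with
$C_0\geq1$. Then $v=\log(C_0\abs w^{C_0}/\abs u)$ is non-negative and
superharmonic on $\Omega=\set{\re w>r}$. It is finite at some point $w_0$.

For large real $x$ we have $v(\vp(x))\geq cx$. Follow the curve
$\vp([x,+\infty))$ until it first reaches distance $1/2$ from $\vp(x)$, and call
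this arc $\Gamma$. Then $v\geq cx$ on $\Gamma$. By Lemma~\ref{lem:branches},
$\Gamma$ lies in $H_{r+1}\cap\set{\abs w\leq\rho}$ with $\rho=C\log x$.

The logarithmic capacity of $\Gamma$ is at least $1/8$. Let $\nu$ be its
equilibrium measure (see~\cite{ransford}), and consider the Green potential
\[
P(w)=\int\log\abs{\frac{w+\bar\zeta-2r}{w-\zeta}}\,d\nu(\zeta).
\]
It is harmonic on $\Omega\setminus\Gamma$ and tends to $0$ on $\partial\Omega$ and
at infinity. Frostman's theorem gives $P\leq C\log\rho$ near $\Gamma$, while
direct estimation of the kernel gives $P(w_0)\geq c\rho^{-2}$. By the minimum
principle,
\[
v(w_0)\geq\frac{cx\,P(w_0)}{C\log\rho}\geq\frac{cx}{(\log x)^3}.
\]
This is absurd for large $x$.
\end{proof}

\begin{lem}\label{lem:periodic}~
\begin{enumerate}[\rm(1)]
\item A tempered $2\pi i$-periodic function $Y$ satisfies
$Y(w)=y_0+O(e^{-\re w})$ for some $y_0\in\C$.
\item If moreover $Y\circ\vp=\vp'Y$ for some branch $\vp$, then $Y=0$.
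\item If $\Phi$ is univalent on $H$ and $\Phi'(w+2\pi i)/\Phi'(w)$ is constant,
then $\Phi'(w)$ has a finite non-zero limit as $\re w\to+\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $Y$ is a holomorphic function of $q=e^{-w}$ that is bounded by a power of
$\log(1/\abs q)$. Its singularity at $q=0$ is therefore removable.

In (2), let $\zeta\to+\infty$ along the real axis. As $\vp'(\zeta)\to0$, we get
$y_0=0$. Hence $Y\approx0$, so $Y\circ\vp=\vp'Y\approx0$, and
Lemma~\ref{lem:exact} applies.

In (3), $\Phi''/\Phi'$ is periodic, and it tends to $0$ by~\eqref{eq:koebe}. It is
$O(e^{-\re w})$ by (1), so $\log\Phi'$ has a finite limit.
\end{proof}

\section{A cohomological equation at infinity}\label{sec:cohom}

In this section $(f_t)$ is a family in $\B$, not necessarily natural, normalized
over a disk $U\subset\C$. We work at one parameter of $U$, which we call $0$.
Objects written without the index $t$, and their dotted derivatives, are taken at
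$t=0$.

\begin{pro}\label{pro:cohom}
Suppose that all short cycles of $f$ lying outside some disk are stationary. Then
there is a holomorphic function $X$ on $\set{\abs z>1}$, with $X(z)=O(z)$ at
infinity, such that
\begin{equation}\label{eq:cohom_tracts}
\dot f=X\circ f-f'X\quad\text{on }\set{\abs f>R}.
\end{equation}
It is the only solution that is holomorphic on $\set{\abs z>2}$ and is $O(z)$ at
infinity.
\end{pro}

\subsection{Rescaling a branch}\label{subs:rescaling}
Fix a branch $\omega$ of $f$, with continuation $\omega_t$. For $k\geq1$ write
\[
\omega_t(w+2\pi ik)=p_k(t)+\e_k(t)\,\Phi_{k,t}(w),
\]
where $p_k(t)=\omega_t(1+2\pi ik)$ and $\e_k(t)=\omega_t'(1+2\pi ik)$. Then
$0<\abs{\e_k(t)}\leq4\pi$. The $\Phi_{k,t}$ are univalent on $H$ and holomorphic
in $t$, and they satisfy~\eqref{eq:koebe}.

\begin{lem}\label{lem:epsilon}
At $t=0$ we have $\liminf_k\abs{\e_k}=0$.
\end{lem}

\begin{proof}
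The image under $\omega$ of the disk of radius $1$ about $1+2\pi ik$ contains the
disk of radius $\abs{\e_k}/4$ about $p_k$. Since $e^\omega$ is injective, these
disks embed disjointly in the cylinder $\C/2\pi i\Z$. For $k\leq K$ they lie in
$\set{\abs{\re w}\leq C\log(2+K)}$. Comparing areas, we find
$\sum_{k\leq K}\abs{\e_k}^2=O(\log K)$.
\end{proof}

Put $\alpha_k=\dot\e_k/\e_k$ and $N_k=\max(\abs{\alpha_k},1,\abs{\dot p_k})$. From
now on $k$ tends to infinity along a subsequence for which $\Phi_{k,t}\to\Phi_t$
locally uniformly in $(t,w)$, and
\begin{equation}\label{eq:limits}
\e_k\to0,\qquad
\frac1{N_k}\,(\alpha_k,\,1,\,\dot p_k)\to(a,b,\kappa)\neq(0,0,0).
\end{equation}
The limit $\Phi=\Phi_0$ is univalent on $H$. By~\eqref{eq:koebe} and Cauchy's
estimate in $t$, the functions $\Phi$, $\dot\Phi$ and $1/\Phi'$ are tempered.
These choices do not depend on the words considered below.

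\subsection{Closing up a word}
A \emph{word} is a map $\theta$ of the form $\vp$ or $\vp\circ\vp_0$, where $\vp$
and $\vp_0$ are branches of $f$. By~\eqref{eq:r1r2}, its continuation $\theta_t$
maps $H_{r_2}$ into $H_1$, and $\abs{\theta_t'}\leq1/16\pi$ there.

\begin{lem}\label{lem:word}
For every word $\theta$ there is a constant $c_\theta$ such that
\begin{equation}\label{eq:word}
b\,\dot\theta+\kappa\,\theta'\approx Y_\theta\circ\theta,
\qquad\text{where}\quad Y_\theta=\frac{c_\theta-a\Phi-b\dot\Phi}{\Phi'} .
\end{equation}
\end{lem}

\begin{proof}
Put $r=r_2+1$, $\Theta_{k,t}=\Phi_{k,t}\circ\theta_t$ and
$\Theta_t=\Phi_t\circ\theta_t$. Define
\[
\psi_{k,t}(x)=\omega_t(\theta_t(x)+2\pi ik)=p_k(t)+\e_k(t)\,\Theta_{k,t}(x).
\]
On $H_{r_2}$ we have $\abs{\psi_{k,t}'}\leq1/4$. Let $n=2$ if $\theta$ is a single
branch, and $n=3$ otherwise. By~\eqref{eq:branch},
\begin{equation}\label{eq:inverse}
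f_t^n\big(e^{\psi_{k,t}(x)}\big)=e^x .
\end{equation}

\noindent{\bf Step 1.--} A row of short cycles.

We claim that $\inf_{H_r}\re\psi_k\to+\infty$. Otherwise, along a subsequence,
$\re\psi_k(y_k)$ is bounded from above for some points $y_k\in H_r$. By
Lemma~\ref{lem:branches}(3), $\theta(y_k)+2\pi ik$ is then bounded. In particular
$\re\theta(y_k)$ is bounded, and the same lemma shows that $y_k$ is bounded. But
then $\theta(y_k)+2\pi ik\to\infty$, a contradiction.

So for large $k$ and every $m\in\Z$, the map $\psi_k+2\pi im$ is a contraction of
$H_r$ into its interior. Let $x_m=x_{k,m}$ be its fixed point, and let $x_m(t)$ be
its continuation for small $t$. By~\eqref{eq:inverse}, $e^{x_m(t)}$ is a fixed
point of $f_t^n$, with multiplier $1/\psi_{k,t}'(x_m(t))$.

Since $\inf_m\re x_{k,m}\to+\infty$, the corresponding cycles of $f$ lie outside
any given disk when $k$ is large. They are therefore stationary. As
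$\dot x_m=\dot\psi_k(x_m)/(1-\psi_k'(x_m))$, this means that the function
\[
V_k=(1-\psi_k')\,\dot\psi_k'+\psi_k''\,\dot\psi_k
\]
vanishes at all the points $x_m$.

\smallskip
\noindent{\bf Step 2.--} Passing to the limit.

The function $W_k=V_k/(\e_kN_k)$ is equal to
\[
\frac1{N_k}\Big[(1-\e_k\Theta_k')(\alpha_k\Theta_k'+\dot\Theta_k')
+\Theta_k''\,(\dot p_k+\e_k\alpha_k\Theta_k+\e_k\dot\Theta_k)\Big].
\]
By Lemma~\ref{lem:branches}(2) and~\eqref{eq:koebe}, we have
$\abs{\Theta_{k,t}(x)}\leq C\abs x^C$ on $H_{r_2}$, uniformly in $k$ and in small
$t$. Cauchy's estimates in $x$ and $t$ give an integer $C_0$, independent of $k$,
such that
\begin{equation}\label{eq:Wbound}
\abs{W_k(x)}\leq C_0\abs x^{C_0}\quad\text{on }H_r .
\end{equation}
By~\eqref{eq:limits}, $W_k$ converges locally uniformly to
$W=a\Theta'+b\dot\Theta'+\kappa\Theta''$.

\smallskip
\noindent{\bf Step 3.--} The limit is negligible.

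We have $x_{m+1}-x_m=2\pi i+\psi_k(x_{m+1})-\psi_k(x_m)$ and
$\abs{\psi_k'}\leq1/4$. Hence
\[
\abs{x_{m+1}-x_m}\leq\frac{8\pi}3\quad\text{and}\quad
\im(x_{m+1}-x_m)\geq\frac{4\pi}3 .
\]
Choose $m_0$ with $\abs{\im x_{m_0}}\leq9$ and put $A=\re x_{m_0}$, so that
$A\to\infty$ with $k$. The points $x_m$ with $0\leq m-m_0\leq A/20$ are distinct,
and they lie within distance $A/2$ of $x_{m_0}$.

Fix $x$ with $s=\re x-r>0$. For $k$ large and these values of $m$, the Blaschke
factor $B_m(x)=(x-x_m)/(x+\bar x_m-2r)$ satisfies
\[
1-\abs{B_m(x)}^2=\frac{4s\,(\re x_m-r)}{\abs{x+\bar x_m-2r}^2}
\geq\frac{4s\cdot A/3}{(2A)^2}=\frac s{3A}.
\]
Thus $\abs{B_m(x)}\leq e^{-s/6A}$, and there are at least $A/20$ such factors.
By~\eqref{eq:Wbound}, the Schwarz lemma applies to $W_k(x)/x^{C_0}$ and gives
$\abs{W_k(x)}\leq C_0\abs x^{C_0}e^{-s/120}$. Letting $k\to\infty$, we obtain
$W\approx0$.

Taking a primitive, we find a constant $c_\theta$ such that
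$a\Theta+b\dot\Theta+\kappa\Theta'\approx c_\theta$. Now
$\Theta'=(\Phi'\circ\theta)\,\theta'$ and
$\dot\Theta=\dot\Phi\circ\theta+(\Phi'\circ\theta)\,\dot\theta$. Multiplying by
the tempered function $1/(\Phi'\circ\theta)$ gives~\eqref{eq:word}.
\end{proof}

\subsection{Exact relations}
The functions $Y_\theta$ are tempered and holomorphic on $H$. Any two of them
differ by a constant multiple of $1/\Phi'$. We shall also use several times that
the branches $\vp$ and $\vp+2\pi i$ have the same derivatives $\vp'$ and $\dot\vp$.

\begin{lem}\label{lem:relation}
We have $b\neq0$. There is a tempered $2\pi i$-periodic function $Y$ on $H$ such
that every branch $\vp$ satisfies
\begin{equation}\label{eq:relation}
b\,\dot\vp=Y\circ\vp-\vp'Y\quad\text{on }H_{r_1}.
\end{equation}
\end{lem}

\begin{proof}
Let $\theta=\vp\circ\vp_0$. The chain rule and~\eqref{eq:word} for $\vp_0$ give
\[
b\dot\theta+\kappa\theta'
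=b\,\dot\vp\circ\vp_0+(\vp'\circ\vp_0)(b\dot\vp_0+\kappa\vp_0')
\approx(b\dot\vp+\vp'Y_{\vp_0})\circ\vp_0 .
\]
Compare this with~\eqref{eq:word} for $\theta$. The tempered function
$b\dot\vp+\vp'Y_{\vp_0}-Y_\theta\circ\vp$ becomes negligible after composition
with $\vp_0$. By Lemma~\ref{lem:exact},
\begin{equation}\label{eq:exact}
b\dot\vp+\vp'Y_{\vp_0}=Y_{\vp\circ\vp_0}\circ\vp\quad\text{on }H_{r_1},
\end{equation}
for all branches $\vp$ and $\vp_0$.

\smallskip
\noindent{\bf Step 1.--} The function $Y_{\vp_0}$ does not depend on the branch
$\vp_0$.

Suppose that $Y_{\vp_0}-Y_{\vp_1}=\gamma/\Phi'$ with $\gamma\neq0$. Subtracting
the two relations~\eqref{eq:exact}, we find for each branch $\vp$ a constant
$\gamma_\vp\neq0$ such that
\[
\frac{\gamma\,\vp'}{\Phi'}=\frac{\gamma_\vp}{\Phi'\circ\vp}.
\]
The left-hand side is the same for $\vp$ and $\vp+2\pi i$. So
$\Phi'(w+2\pi i)/\Phi'(w)$ is constant on $\vp(H_{r_1})$, and hence on $H$. By
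Lemma~\ref{lem:periodic}(3), $\vp'(x)\to\gamma_\vp/\gamma\neq0$ as $x\to+\infty$.
This contradicts Lemma~\ref{lem:branches}(2).

Let $Y$ be the common value of the $Y_{\vp_0}$. Relation~\eqref{eq:word} for $\vp$
and for $\vp+2\pi i$ shows that $Y(\vp+2\pi i)\approx Y(\vp)$. By
Lemma~\ref{lem:exact}, $Y$ is periodic. It is therefore bounded on $H_1$.

\smallskip
\noindent{\bf Step 2.--} We have $Y_{\vp\circ\vp_0}=Y$.

Fix $\vp_0$ and write $Y_{\vp\circ\vp_0}=Y+\delta_\vp/\Phi'$. Suppose that
$\delta_\vp\neq0$. Since $Y$ is periodic, relation~\eqref{eq:exact} for $\vp$ and
for $\vp+2\pi i$ yields
\[
\frac{\delta_\vp}{\Phi'(w)}=\frac{\delta_{\vp+2\pi i}}{\Phi'(w+2\pi i)} .
\]
Once more, $\Phi'$ has a finite non-zero limit. On the other hand,
subtracting~\eqref{eq:word} for $\vp$ from~\eqref{eq:exact} gives
\[
\vp'\,(Y-\kappa)\approx\frac{\delta_\vp}{\Phi'\circ\vp}.
\]
As $x\to+\infty$, the left-hand side tends to $0$ and the right-hand side does
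not. So $\delta_\vp=0$, and~\eqref{eq:exact} becomes~\eqref{eq:relation}.

\smallskip
\noindent{\bf Step 3.--} The constant $b$ is non-zero.

Suppose that $b=0$. Then~\eqref{eq:relation} and Lemma~\ref{lem:periodic}(2) give
$Y=0$. As $\Phi$ is not constant, the formula for $Y$ in~\eqref{eq:word} forces
$a=0$. Moreover~\eqref{eq:word} now reads $\kappa\vp'\approx0$, so $\kappa=0$.
This contradicts~\eqref{eq:limits}.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:cohom}}
Put $X(z)=b^{-1}z\,Y(\log z)$ for $\abs z>1$. This function is single-valued, and
it is $O(z)$ by Lemma~\ref{lem:periodic}(1). If $\abs{f(z)}>R$, write
$f(z)=e^\zeta$ and $z=e^{\vp(\zeta)}$, where $\vp$ is a branch and
$\zeta\in H_{r_1}$. Differentiating~\eqref{eq:branch} in $t$ and in $\zeta$ gives
\[
\dot f(z)=-zf'(z)\,\dot\vp(\zeta)\quad\text{and}\quad zf'(z)\,\vp'(\zeta)=f(z).
\]
With these formulas, \eqref{eq:relation} is exactly~\eqref{eq:cohom_tracts}.

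For uniqueness, write the difference of two solutions as $z\,Y_0(\log z)$. Then
$Y_0$ is tempered and periodic, and $Y_0\circ\vp=\vp'Y_0$. It vanishes by
Lemma~\ref{lem:periodic}(2). \qed

\section{From infinity to the whole plane}\label{sec:affine}

It remains to show that $X$ is affine. Equation~\eqref{eq:cohom_tracts} then
holds on all of $\C$, by analytic continuation. This requires information on the
set where $f$ is small. We get it from naturality in \S\ref{subs:natural}, and
from stationarity at nearby parameters in \S\ref{subs:general}.

\subsection{Natural families}\label{subs:natural}

\begin{proof}[Proof of Theorem~\ref{mthm:infinitesimal}]
Normalize the family near $0$, and let $X$ be given by
Proposition~\ref{pro:cohom}. Write $X(z)=\alpha z+\beta+h(z)$ with $h(z)=O(1/z)$.
The function
\[
G=\dot f+f'X-\alpha f-\beta
\]
is holomorphic on $\set{\abs z>1}$. On $\set{\abs f>R}$ it equals $h\circ f$, so
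$\abs G\leq C/\abs f$ there.

Differentiating~\eqref{eq:natural} gives $\dot f=\dot\tau\circ f-f'\dot\sigma$.
The function $\dot\tau$ is bounded on compact sets. For $z\neq0,1$, the function
$t\mapsto(\sigma_t(z)-\sigma_t(0))/(\sigma_t(1)-\sigma_t(0))$ omits the values $0$
and $1$. Landau's theorem then gives $\dot\sigma(z)=O(\abs z\log\abs z)$ at
infinity. So for large $z$ with $\abs{f(z)}\leq R$,
\[
\abs{G(z)}\leq C+C\abs z^2\abs{f'(z)}\leq C+CR\abs z^2\abs{\frac{f'(z)}{f(z)}} .
\]

Let $m(\rho,u)$ be the mean of $\log^+\abs u$ on the circle $\abs z=\rho$. Since
$f$ is transcendental, $\log\rho=o(m(\rho,f))$. Nevanlinna's lemma on the
logarithmic derivative~\cite[Ch.~2]{hayman} states that
$m(\rho,f'/f)=O(\log\rho+\log m(\rho,f))$ outside a set of radii of finite
measure. Outside that set, our two bounds on $G$ give $m(\rho,G)=o(m(\rho,f))$.

Suppose that $G\neq0$. The mean of $\log\abs G$ on $\abs z=\rho$ is a convex
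function of $\log\rho$, so it is at least $-C\log\rho$. Therefore
\[
m(\rho,1/G)\leq m(\rho,G)+C\log\rho=o(m(\rho,f))
\]
for the same radii. But the bound $\abs G\leq C/\abs f$ on $\set{\abs f>R}$ gives
$m(\rho,1/G)\geq m(\rho,f)-C$. This contradiction shows that $G=0$, and hence
$h=0$.
\end{proof}

\begin{rem}
Some control on the family is necessary. The deformation
$f_t(z)=f(z)+t\,(f^6(z)-z)^2$, where $f^6$ is the sixth iterate, preserves every
short cycle of $f$ together with its multiplier.
\end{rem}

\subsection{Arbitrary families}\label{subs:general}

\begin{thm}\label{thm:stationary}
Let $(f_t)_{t\in\Lambda}$ be a family in $\B$. Suppose that for each
$t\in\Lambda$, all short cycles of $f_t$ lying outside some disk, which may depend
on $t$, are stationary. Then the family is trivial.
\end{thm}

\begin{proof}
Any two points of $\Lambda$ are joined by a chain of small holomorphic disks. It
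is thus enough to prove triviality over a disk $U\subset\C$ on which the family is
normalized. For $t\in U$, let $X_t$ be given by Proposition~\ref{pro:cohom}.

\smallskip
\noindent{\bf Step 1.--} Continuity of $X_t$ on a subdisk.

For an integer $L\geq1$, let $E_L$ be the set of $t\in U$ such that
$\abs{X_t(z)}\leq L\abs z$ for $\abs z>2$. By Montel's theorem and the uniqueness
in Proposition~\ref{pro:cohom}, $E_L$ is closed in $U$. For the same reason
$t\mapsto X_t$ is continuous on $E_L$, for locally uniform convergence on
$\set{\abs z>2}$. The sets $E_L$ cover $U$. By Baire's theorem, one of them
contains a disk $U_1$.

\smallskip
\noindent{\bf Step 2.--} The function $X_{t_0}$ is affine for every $t_0\in U_1$.

Take $s_0>0$ such that $e^{Ls_0}<3/2$ and $[t_0,t_0+s_0]\subset U_1$. For
$0\leq s\leq s_0$, let $\chi_s$ be the flow from time $0$ to time $s$ of the
equation $dz/ds=X_{t_0+s}(z)$. It is holomorphic on $\set{\abs z>3}$, and
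$\frac23\abs z\leq\abs{\chi_s(z)}\leq\frac32\abs z$.

For $\abs z>3$, put $w(s)=f_{t_0+s}(\chi_s(z))$. By~\eqref{eq:cohom_tracts}, we
have $dw/ds=X_{t_0+s}(w)$ whenever $\abs w>R$. Consequently:
\begin{itemize}
\item if $\abs{w(0)}>2R$, then $w(s)=\chi_s(w(0))$;
\item if $\abs{w(0)}\leq2R$, then $\abs{w(s)}\leq3R$.
\end{itemize}
Fix $s$ and write $\chi_s(z)=\alpha z+\beta+h(z)$ with $h(z)=O(1/z)$. The function
\[
G=f_{t_0+s}\circ\chi_s-\alpha f_{t_0}-\beta
\]
equals $h\circ f_{t_0}$ where $\abs{f_{t_0}}>2R$, and it is bounded on
$\set{\abs z>3}$. So it is holomorphic at infinity. Along the points where
$f_{t_0}$ attains its maximum modulus on circles, it decays faster than any power
of $1/\abs z$. Hence $G=0$ and $h=0$. Thus every $\chi_s$ is affine, and so is its
derivative $X_{t_0}$ at $s=0$.

\smallskip
\noindent{\bf Step 3.--} Conclusion.

For $t\in U_1$, the entire functions $\dot f_t$, $f_t-zf_t'$ and $1-f_t'$ are
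linearly dependent, by Step 2. This is an analytic condition on $t$, so it holds
on all of $U$. The last two functions are always independent, since a relation
between them would make $f_t$ affine. Hence
\[
\dot f_t=\alpha(t)\,(f_t-zf_t')+\beta(t)\,(1-f_t')
\]
with $\alpha$ and $\beta$ holomorphic on $U$. The flow of the linear equation
$dz/dt=\alpha(t)z+\beta(t)$ consists of affine maps, and it conjugates the $f_t$
to one another.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Isospectral functions}

\begin{proof}[Proof of Theorem~\ref{mthm:isospectral}]
The multiplier of a repelling short cycle is locally a holomorphic function of
$t$. Its modulus takes countably many values, so it is constant. By
Lemma~\ref{lem:proper}, all short cycles outside some disk are repelling. Hence
Theorem~\ref{thm:stationary} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:local}]
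Take $U'$ as in Lemma~\ref{lem:persist}. Let $\mathcal C$ be the set of short
cycles that move holomorphically over $U'$ as repelling cycles. Write
$\lambda_\gamma(t)$ for the multiplier of $\gamma\in\mathcal C$, and put
\[
Z=\set{t\in U'\,;\ \lambda_\gamma(t)=\lambda_\gamma(t_0)
\text{ for all }\gamma\in\mathcal C}.
\]
This is an analytic subset of $U'$. Near $t_0$ it is defined by finitely many of
these equations. The set $\Mult_{\leq3}(f_{t_0})$ is discrete, by
Lemma~\ref{lem:proper}. So any $t$ close enough to $t_0$ with
$\Mult_{\leq3}(f_t)\subset\Mult_{\leq3}(f_{t_0})$ satisfies these finitely many
equations. It then lies on an irreducible component $Z_0$ of $Z$ through $t_0$.

Pull the family back to a desingularization of $Z_0$. At every parameter, the
short cycles outside a large disk belong to $\mathcal C$, so they are stationary
in the new family. By Theorem~\ref{thm:stationary}, $f_t$ is conjugate to
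$f_{t_0}$.
\end{proof}

\begin{eg}\label{eg:infinite}
Fix $\lambda\neq0$. For $n\geq1$, choose $\mu$ with $\mu^n=\lambda$, and put
$p(z)=z^n$ and $h(w)=\mu e^{w/n}$. Then $p\circ h(w)=\lambda e^w$. The map $p$
induces a bijection from the periodic points of $h\circ p$ to those of $p\circ h$,
and it preserves periods and multipliers. The functions
$h\circ p(z)=\mu\exp(z^n/n)$ therefore all have the same multipliers in every
period. They have at most two singular values. No two of them are conjugate, since
their orders differ.
\end{eg}

\begin{que}
Let $f$ have finite type. Does $M_f$ contain only finitely many conjugacy classes
with the same multipliers as $f$? Can period $3$ be dropped from
Theorems~\ref{mthm:isospectral} and~\ref{mthm:local}, as it can for polynomials
by~\cite{huguin}?
\end{que}

\subsection{Bifurcations}
Let $(f_t)_{t\in\Lambda}$ be a family in $\B$. The set
\[
\Per_n=\set{(t,z)\in\Lambda\times\C\,;\ f_t^n(z)=z}
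\]
is a hypersurface with discrete fibres over $\Lambda$. It carries the holomorphic
function $\lambda(t,z)=(f_t^n)'(z)$. An irreducible component may have infinitely
many sheets, so it need not satisfy Liouville's theorem even when $\Lambda$ does.
Lemma~\ref{lem:proper} gets around this difficulty.

\begin{pro}\label{pro:liouville}
Suppose that $\Lambda$ is quasi-projective, and let $\Sigma$ be an irreducible
component of $\Per_n$. Then $\lambda$ is constant on $\Sigma$, or
$\lambda(\Sigma)$ is dense in $\C$.
\end{pro}

\begin{proof}
Suppose that $\lambda(\Sigma)$ misses a disk centred at $w_0$. Define
\[
u(t)=\sup\set{\abs{\lambda(t,z)-w_0}^{-1}\,;\ (t,z)\in\Sigma},
\]
with $u(t)=0$ if the fibre is empty. This function is bounded and is not
identically zero.

Fix $\eta>0$ and $t_1\in\Lambda$. By Lemma~\ref{lem:proper} there is a $\rho$ such
that, for $t$ near $t_1$, only points with $\abs z<\rho$ contribute to
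$\max(u,\eta)$. We may assume that $f_{t_1}^n$ has no fixed point of modulus
$\rho$. Over a neighbourhood of $t_1$, the set $\Sigma\cap\set{\abs z<\rho}$ is
then empty or a finite branched covering. So $\max(u,\eta)$ is continuous and
plurisubharmonic, and the supremum is attained wherever $u>0$.

A bounded plurisubharmonic function on a connected quasi-projective manifold is
constant. Letting $\eta\to0$, we see that $u$ is a positive constant. The
holomorphic function $1/(\lambda-w_0)$ thus attains its maximum modulus on the
irreducible space $\Sigma$, and so it is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:stable}]
By Theorem~\ref{thm:stationary}, some $f_{t_1}$ has repelling short cycles that
are not stationary, and these can be taken outside any given disk. Let $z_1$ be a
point of such a cycle and let $n\leq3$ be its period. Let $\Sigma$ be the
component of $\Per_n$ through $(t_1,z_1)$. By Proposition~\ref{pro:liouville},
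$\lambda(\Sigma)$ is dense in $\C$. Since the points of exact period $n$ are dense
in $\Sigma$, this proves the first assertion. Now join $(t_1,z_1)$ by a path in
$\Sigma$ to a point where $\abs\lambda<1$. Along the projected path the cycle does
not stay repelling, so the family is not stable.
\end{proof}

\subsection{Root-finding algorithms}

\begin{proof}[Proof of Corollary~\ref{mcor:algorithm}]
Let $(T_p)_{p\in\Lambda}$ be a generally convergent family in $\B$, and put
$\mathcal R=\set{(p,z)\in\Lambda\times\C\,;\ p(z)=0}$. This variety is irreducible.

Suppose first that the family is non-trivial. In the preceding proof, choose $z_1$
so large that it is not a root of the corresponding polynomial. Then
$\Sigma\not\subset\mathcal R$, so some point of $\Sigma\setminus\mathcal R$
satisfies $\abs\lambda<1$. This attracting cycle persists for nearby $p$. Its basin
gives an open set of pairs $(p,z)$ whose orbits do not converge to a root, a
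contradiction.

So the family is trivial. The limit of a convergent orbit is a fixed point. Hence,
for a dense set of $p$, some root of $p$ is fixed by $T_p$. Since $\mathcal R$ is
irreducible and finite over $\Lambda$, the function $T_p(z)-z$ vanishes on all of
$\mathcal R$. Thus the roots of every $p\in\Lambda$ are the image, under an affine
map, of $d$ fixed points of one and the same entire function. This allows only
countably many configurations of roots up to affine maps. When $d\geq3$ there are
uncountably many.
\end{proof}

\begin{eg}\label{eg:sine}
For $p(z)=(z-m)^2-\delta^2$ with $\delta\neq0$, put
\[
T_p(z)=m+\delta\sin\frac{\pi(z-m)}{2\delta}.
\]
This expression is even in $\delta$, so it depends holomorphically on $p$. The
singular values of $T_p$ are the two roots $m\pm\delta$, and both are
superattracting fixed points. By~\cite{EL}, their basins make up the Fatou set,
which is dense. So $(T_p)$ is a generally convergent algorithm of finite type in
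degree $2$.
\end{eg}

\end{document}
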